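\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Rq}[Th]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\U}{\mathbb{U}}
\newcommand{\Pm}{\mathcal{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\ab}{\underline{\alpha}}
\newcommand{\eb}{\overline{\eth}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dn}[1]{\big[\!\big[#1\big]\!\big]}
\renewcommand{\Re}{\operatorname{Re}}

\title{Global existence and decay for the massless Vlasov-Maxwell system\\ on subextremal Kerr spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
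We study the massless Vlasov-Maxwell system outside a Kerr black hole, in the whole range $|a|<M$ and without symmetry. We prove that small smooth data on a hyperboloidal slice, with a particle density compactly supported in the exterior and away from zero momentum, give rise to global solutions. The support may meet the trapped set and the ergoregion. The velocity averages and their derivatives decay exponentially, and the electromagnetic field converges to a Coulomb solution. The main step is to write the particle density as a superposition of characteristic functions of regions bounded by graphs over the unstable manifold of the trapped set. These graphs are as regular as the electromagnetic field, and their Sobolev norms grow at a rate which does not depend on the order. This compensates for the derivatives lost in the decay estimates for the Maxwell equations.
\end{abstract}

\tableofcontents

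\section{Introduction and preliminaries}

This article establishes the nonlinear stability of the vacuum for a plasma of massless charged particles outside a fixed Kerr black hole, of mass $M>0$ and rotation parameter $|a|<M$. In Boyer-Lindquist coordinates $(t,r,\theta,\phi)$, the metric $g$ is given by
$$|\kappa|^2g^{-1}=-\frac1\Delta\big((r^2+a^2)\partial_t+a\partial_\phi\big)^2+\Delta\partial_r^2+\partial_\theta^2+\Big(a\sin\theta\,\partial_t+\frac{\partial_\phi}{\sin\theta}\Big)^2,$$
where $\kappa:=r-ia\cos\theta$, $\Delta:=r^2-2Mr+a^2$ and $r>r_+:=M+\sqrt{M^2-a^2}$. The plasma is described by a particle density $f$, defined on the bundle of future oriented null covectors $v\neq0$, and by a real two-form $F$. They solve the Vlasov-Maxwell system
\begin{gather}
v^\mu\partial_\mu f+\Big(-\frac12\partial_\mu g^{\beta\gamma}v_\beta v_\gamma+F_{\mu\beta}v^\beta\Big)\partial_{v_\mu}f=0,\label{V}\\
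\dr F=0,\qquad \dr{\star F}=J[f]:=\int f\,\iota_{g^{-1}(v,\cdot)}\mathrm{vol}_g\,\dr\mu_g(v),\label{Mx}
\end{gather}
where $\dr\mu_g$ is the invariant measure on the light cone. Particles close to a trapped null geodesic interact with the field for arbitrarily long times. We show that small solutions are nevertheless global and satisfy, for instance,
$$\Big|\int f\,|v_t|^2\,\dr\mu_g\Big|\leq \frac{C\epsilon}{r^2}\,e^{-\nu\tau}.$$
Here $\epsilon$ is the size of the data, $\tau$ is a hyperboloidal time and $\nu>0$ depends only on $(M,a)$. The full statement is Theorem \ref{main}, which requires some notation.

\subsection{The exterior of Kerr spacetime}

We use the minimal gauge coordinates of \cite{PM},
$$\dr\tau=\dr t+\Big(\frac{r^2+a^2}{\Delta}-2-\frac{4M}{r}\Big)\dr r,\qquad x=\frac1r,\qquad \dr\varphi=\dr\phi+\frac a\Delta\dr r .$$
Let $T:=\partial_\tau$, $\Phi:=\partial_\varphi$, $x_+:=1/r_+$ and $\mu(x):=1-2Mx+a^2x^2$. The outgoing and ingoing principal null directions are spanned by
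\begin{equation}\label{LL}
L:=-\mu\partial_x+4M(2M-a^2x)T+2a\Phi,\qquad \Lb:=x^2\partial_x+2(1+2Mx)T.
\end{equation}
For $\xi$ tangent to the unit sphere, set $\widehat\xi:=\xi+a\,g_{\Sp}(\xi,\Phi)T$. If $(\xi,\xi^\perp)$ is a direct orthonormal basis, then
$$G:=|\kappa|^2g^{-1}=-\tfrac12(L\otimes\Lb+\Lb\otimes L)+\widehat\xi\otimes\widehat\xi+\widehat{\xi^\perp}\otimes\widehat{\xi^\perp}.$$
This inverse metric is smooth on $\R_\tau\times X$, where $X:=[0,x_+]\times\Sp$. The boundary consists of null infinity $\{x=0\}$ and of the event horizon $\{x=x_+\}$. No future causal curve enters through it. As $a^2x<M$ on $X$,
\begin{equation}\label{signs}
\mu'<0,\qquad L(\tau)\Lb(\tau)>8M^2>a^2 .
\end{equation}
In particular the level sets $\Sigma_\tau$ of $\tau$ are spacelike for $G$, up to the boundary.

The system \eqref{V}-\eqref{Mx} is conformally invariant. Indeed, replacing $g^{-1}$ by $G$ multiplies the vector field in \eqref{V} by $|\kappa|^2$ on the light cones, and changes neither $\star F$ nor $J[f]$. We work with $G$ from now on.

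Let $\U\simeq SO_3(\R)$ be the unit tangent bundle of $\Sp$. We view spin-weighted functions as functions of $\xi\in\U$. The rotation generators lift to a frame $\Omega_1,\Omega_2,\Omega_3=\Phi$ of $\U$. We call $Z\in\{T,\Omega_1,\Omega_2,\Omega_3\}$ the \emph{tangential derivatives} and we write
$$|u|_j:=\sum_{|I|\leq j}|Z^Iu|.$$
The norms $C^j(\Sigma_\tau)$ and $H^j(\Sigma_\tau)$ involve all derivatives $\partial_x^lZ^I$ with $l+|I|\leq j$. Unless stated otherwise, integrals are taken with respect to $\dr\tau$, $\dr x$ and the Haar measure of $\U$. The constants implicit in $\lesssim$ never depend on the solution or on the length of the time interval.

\subsection{Vlasov fields in the cotangent formulation}

Let $\Pm$ be the bundle of nonzero future null covectors over $\Sigma_\tau\simeq X$, and $\dr\mu_\Pm$ the measure induced by $G$ on its fibres. For $v\in\Pm$, set
$$E:=-v(T),\quad \ell:=v(\Phi),\quad v_L:=v(L)\leq0,\quad v_{\Lb}:=v(\Lb)\leq 0,\quad k^2:=v(\widehat\xi\,)^2+v(\widehat{\xi^\perp})^2=v_Lv_{\Lb}.$$
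The quantities $E$, $\ell$ and $k$ are constant along null geodesics, $k^2$ being Carter's constant \cite{Ca}. We write \eqref{V} as $\mathbf X_Ff=0$, with the normalisation $\mathbf X_F\tau=1$.

A compact set $\K\subset\Pm$ is \emph{admissible} if it contains no null generator of the boundary, that is, no point where $x=v_{\Lb}=0$ or $x-x_+=v_L=0$. Every compact subset of $\Pm\cap\{r_+<r<+\infty\}$ is admissible.

\subsection{The null components of the electromagnetic field}

For $\xi\in\U$, let $\mathfrak m:=\widehat\xi+i\widehat{\xi^\perp}$. We identify $F$ with the three complex functions
$$\alpha:=\frac{\kappa}{\overline\kappa}F(L,\mathfrak m),\qquad \varrho:=\frac{\kappa}{2\overline\kappa}\big(F(L,\Lb)+F(\overline{\mathfrak m},\mathfrak m)\big),\qquad \ab:=\frac{\kappa}{\overline\kappa}F(\overline{\mathfrak m},\Lb).$$
Let $\eth$ be the lift of $\mathfrak m$ to $\R\times\U$ which is horizontal for the Levi-Civita connection of $\Sp$. It is a divergence free complex vector field. On functions of spin $s$ and at $\xi=\partial_\theta$, it reads $\partial_\theta+\frac{i}{\sin\theta}\Phi+ia\sin\theta\,T-s\cot\theta$. The equations $\dr F=0$, $\dr{\star F}=J$ take the Newman-Penrose form
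\begin{align}
L\varrho&=\kappa^2\eb(\kappa^{-2}\alpha)+J_1,& \kappa^2\Lb(\kappa^{-2}\alpha)&=\eth\varrho+J_2,\label{P1}\\
\kappa^2\Delta^{-1}L(\Delta\kappa^{-2}\ab)&=\eb\varrho+J_3,& \Lb\varrho&=\kappa^2\eth(\kappa^{-2}\ab)+J_4,\label{P2}
\end{align}
where the $J_i$ are combinations of the components of $J$ with smooth stationary coefficients. We refer to \cite[Section 1.2]{Ma}, where the unknowns are $\alpha/2\kappa$, $\varrho$ and $\ab/2\kappa$. Once the derivatives are expanded, the coefficients of order zero are
$$-2\kappa^{-1}\eb\kappa=O(x),\qquad 2\kappa^{-1}=2x+O(x^2),\qquad \partial_r\Delta-2\kappa^{-1}\Delta,\qquad -2\kappa^{-1}\eth\kappa=O(x).$$
All four are smooth on $[0,x_+]\times\U$.

For $q\in\mathbb C$, the \emph{Coulomb field} $F_q$ is the stationary source-free solution $(\alpha,\varrho,\ab)=(0,q,0)$. If $S$ is a sphere of constant $(\tau,x)$, the map $q\mapsto(\int_SF_q,\int_S\star F_q)$ is an isomorphism $\mathbb C\to\R^2$ which does not depend on $S$ (see \cite{Ma}). The \emph{charge} of a two-form $F$ on $S$ is the number $q$ for which $F$ and $F_q$ have the same two integrals.

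\subsection{Statement of the main result}

An initial data set consists of a smooth compactly supported function $f_0$ on $\Pm$ and of smooth values $F_0$ of $F$ on $\Sigma_0\simeq X$, satisfying the pull-back of \eqref{Mx} to $\Sigma_0$. Smoothness is always meant up to the boundary of $X$.

\begin{Th}\label{main}
Let $|a|<M$. There exist $\nu>0$ and, for any $m\geq1$, an integer $N_m$ with the following property. For any admissible $\K\subset\Pm$ there is $\epsilon_0>0$ such that any initial data set with
$$\operatorname{supp}f_0\subset\K,\qquad \epsilon:=\|f_0\|_{C^{N_m}}+\|F_0\|_{C^{N_m}}\leq\epsilon_0,$$
gives rise to a unique smooth solution $(f,F)$ of \eqref{V}-\eqref{Mx} on $\{\tau\geq0\}$. It satisfies the following estimates.
\begin{itemize}
\item Bounds on the momenta. The support of $f(\tau)$ stays in a fixed compact subset of $\Pm$.
\item Exponential decay of the velocity averages. For any $w\in C^\infty(\Pm)$ and all $\tau\geq0$,
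$$\Big\|\int_\Pm fw\,\dr\mu_\Pm\Big\|_{C^m(\Sigma_\tau)}\lesssim_w\epsilon\,e^{-\nu\tau}.$$
\item Convergence to a Coulomb field. There is $q_\infty\in\mathbb C$, with $|q_\infty|\lesssim\epsilon$, such that for any $R>r_+$,
$$\sup_{\tau\geq0}\,(1+\tau)^{\frac34}\sup_{\Sigma_\tau\cap\{r\leq R\}}|F-F_{q_\infty}|_m+\int_0^{+\infty}\sup_{\Sigma_\tau\cap\{r\leq R\}}|F-F_{q_\infty}|_m\,\dr\tau\lesssim_R\epsilon .$$
\item Bounds up to null infinity. On $\{\tau\geq0\}$, we have $x^{\frac34}|\alpha|_m+|\varrho|_m+|\ab|_m\lesssim\epsilon$.
\end{itemize}
\end{Th}

The system is invariant under $(f,F)\mapsto(b^{-2}f(\cdot,v/b),bF)$ for $b>0$. Applying this to the solution with data $(f_0/b,F_0/b)$, we can allow large fields and large charge densities if the particles are energetic enough.

\begin{Cor}
Let $(f_0,F_0)$ be an initial data set of any size, with $\operatorname{supp}f_0$ admissible. For $b$ large enough, the data $(b^{-3}f_0(\cdot,v/b),F_0)$, which have the same current, give rise to a global solution. Its current decays exponentially and its field converges locally to a Coulomb field.
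\end{Cor}

\begin{Rq}
The set $\K$ may contain trapped geodesics and particles of negative energy, and no neutrality is assumed. The sign of $f$ plays no role. The proof applies without change to finitely many species.
\end{Rq}

\begin{Rq}
As $\K$ is compact in $\Pm$, $f_0$ vanishes for small momenta. Without such a condition, local classical solutions can fail to exist even in Minkowski space \cite[Proposition 8.1]{B1}.
\end{Rq}

\begin{Rq}
The rate $3/4$ is what the proof needs and is not expected to be sharp. Massive particles, which have stable bound orbits, and extremal black holes are not covered.
\end{Rq}

\subsection{Trapping and level sets}

In Minkowski space, small data global existence for the Vlasov-Maxwell system goes back to Glassey-Strauss \cite{GS}, and the massless case was treated by Bigorgne \cite{B2}. On black holes, the two equations have been studied separately. Decay for Maxwell fields was proved by Blue \cite{Bl} for $a=0$ and by Andersson-Blue \cite{AB} for $|a|\ll M$ (see also Ma \cite{Ma}). For all $|a|<M$, the extreme components were estimated by Shlapentokh-Rothman and Teixeira da Costa \cite{ST} and by Millet \cite{Mi}, and the whole field by Benomio and Teixeira da Costa \cite{BT}.

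For the linear massless Vlasov equation, Andersson-Blue-Joudioux \cite{ABJ} proved integrated decay when $|a|\ll M$. Pointwise decay of velocity averages was obtained on Schwarzschild by Bigorgne \cite{B3} and on Reissner-Nordstr\"om by Weissenbacher \cite{We}. Bigorgne and Velozo Ruiz \cite{BV} then controlled their first derivatives on Schwarzschild, using a commutator adapted to trapping. The closest nonlinear result is the asymptotic stability of Schwarzschild for the spherically symmetric Einstein-massless Vlasov system, due to Velozo Ruiz \cite{Ve}. See also Eo \cite{Eo} for massive particles on long time intervals, again in spherical symmetry. We know of no earlier stability result for the Vlasov-Maxwell system on a black hole without symmetry, even for $a=0$.

The difficulty is that trapping affects the two equations in ways that do not fit together. Decay estimates for $F$ lose derivatives and give only polynomial rates. Derivatives of $f$ of order $N$ grow like $e^{cN\tau}$. Commuting \eqref{V} with a Killing field $Z$ does not avoid this growth, since it creates the term $\mathcal L_ZF\cdot\nabla_vf$. Our proof has three ingredients.
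\begin{enumerate}
\item At late times the particles are close to the unstable manifold $\{z=0\}$ of the trapped set, where $z$ is a \emph{momentum} coordinate. We write $f$ as the difference of two solutions which are monotone in $z$, and we follow their level sets $\{z=h\}$. Velocity averages become integrals of smooth functions of the $h$'s, in which no derivative of $h$ appears.
\item The graphs approach each other exponentially fast. This gives the decay of $J[f]$ in $L^\infty$.
\item The graphs and $F$ obey $H^N$ estimates without loss, with a growth rate \emph{independent of $N$}. By interpolation, $J[f]$ decays with any prescribed number of derivatives if $N$ is large enough. The loss in the decay estimates for $F$ is then harmless.
\end{enumerate}

Following level sets is the principle of the water-bag model \cite{BF,Be}; see \cite{BEH} for related reformulations. The evolution of $h$ is a time dependent graph transform, a tool used by Hintz \cite{Hi} to construct unstable manifolds on asymptotically Kerr spacetimes. To define $z$, we factorise a conserved quantity which vanishes on trapped geodesics, as was done for $a=0$ in \cite[Section 3]{B3} and \cite{BV}. Apart from classical material, we use two results without proof: the normal hyperbolicity of the trapped set (Theorem \ref{Dy}) and local decay for the Teukolsky equation (Theorem \ref{Mil}).

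\subsection{Structure of the paper}

Section \ref{sec2} describes the geodesic flow near the unstable manifold. Sections \ref{sec3} and \ref{sec4} concern the linear Maxwell equations with a source. The first gives the estimate without loss and the second gives decay. Section \ref{sec5} contains the estimates for the velocity averages in a given field. Theorem \ref{main} is proved in Section \ref{sec6}.

\section{The unstable manifold of the trapped set}\label{sec2}

On $\Pm\cap\{k>0\}$ we use the coordinates $(x,\xi,k,\varsigma)\in[0,x_+]\times\U\times\R_+^*\times\R$ defined by
$$v(\widehat\xi\,)=k,\qquad v(\widehat{\xi^\perp})=0,\qquad |v_L|=ke^\varsigma,\qquad|v_{\Lb}|=ke^{-\varsigma}.$$
This section is devoted to the following result.

\begin{Pro}\label{geo}
There exist a smooth function $z=c(x,\xi)(\varsigma-\varsigma_*(x,\xi))$, with $c>0$, and constants $z_1,\nu>0$ and $0<x_1<x_2<x_+$ such that, on $\{k>0,\ |z|\leq z_1\}$,
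$$\mathbf X_0=\partial_\tau+A_0(x,\xi,z)\cdot\partial_{(x,\xi)}-\lambda(x,\xi,z)\,z\,\partial_z,$$
and the following properties hold.
\begin{enumerate}
\item $\lambda\geq3\nu$. Moreover $A_0^x<0$ for $x\leq x_1$ and $A_0^x>0$ for $x\geq x_2$.
\item For any $\delta>0$, there is a Riemannian metric $\mathfrak g$ on $[0,x_+]\times\U$ such that $\mathcal L_{A_0(\cdot,0)}\mathfrak g\geq-2\delta\mathfrak g$.
\item Let $\K$ be admissible. There are $0<k_1<k_2$ and, for any $0<z_0\leq z_1$, a time $\tau_0$ such that any trajectory of $\mathbf X_0$ which starts in $\K$ and is still over $X$ at time $\tau_0$ then lies in $\{2k_1\leq k\leq k_2/2,\ |z|\leq z_0/4\}$.
\end{enumerate}
\end{Pro}

We will use the following result of Dyatlov \cite[Section 3.2]{Dy}, first obtained for small $|a|$ by Wunsch-Zworski \cite{WZ}. It is part of the statement that the trapping is $r$-normally hyperbolic for every $r$.

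\begin{Th}\label{Dy}
Let $|a|<M$. Restrict the null geodesic flow, parameterised by $t$, to the trapped set modulo time translations and dilations of $v$. For any $\delta>0$, its differential at time $t$ is $O(e^{\delta|t|})$.
\end{Th}

As $r$ is constant on each trapped geodesic, the same holds for the parameter $\tau$.

\subsection{The radial motion}

A dot denotes the derivative along the Hamiltonian flow of $\frac12G(v,v)$. The function $\dot\tau$ is positive on $\Pm$. By \eqref{LL}, we have $x^2L+\mu\Lb=2(1+a^2x^2)T+2ax^2\Phi$, so that
\begin{equation}\label{W}
W(x):=(1+a^2x^2)E-ax^2\ell=\tfrac12\big(x^2|v_L|+\mu|v_{\Lb}|\big),\qquad \dot x=\tfrac12\big(x^2|v_L|-\mu|v_{\Lb}|\big).
\end{equation}
The radial motion obeys $\dot x^2=\mathcal R(x)$ and $\ddot x=\frac12\mathcal R'(x)$, where $\mathcal R:=W^2-x^2\mu k^2$. In the variable $u=r^2$,
$$\mathcal R=x^4D\,(D+2k\Upsilon),\qquad \Upsilon(u):=\sqrt\Delta,\qquad D(u):=(u+a^2)E-a\ell-k\Upsilon(u).$$
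For $0<x<x_+$ we have $W>0$ along a geodesic, hence $D\geq0$.

The function $\sqrt\Delta$ increases with $r$ and has second derivative $(a^2-M^2)\Delta^{-3/2}$. Therefore $\Upsilon''<0$, and $\Upsilon'$ decreases from $+\infty$ to $0$ on $]r_+^2,+\infty[$. In particular $D''>0$ when $k>0$. We call a geodesic \emph{critical} if $k>0$ and $D$ has a double zero in $]r_+^2,+\infty[$. We denote by $x_*$ the corresponding value of $x$.

\begin{Lem}\label{class}
A geodesic starting in an admissible set either crosses $\partial X$ transversally at a finite time and at a point of $\Pm$, or is critical and satisfies $(x,\dot x)\to(x_*,0)$.
\end{Lem}

\begin{proof}
If it starts on $\partial X$, it leaves at once by \eqref{W} and admissibility. If it starts in the interior and $k=0$, it is an integral curve of $L$ or $\Lb$, and the first case holds.

Suppose $k>0$. By convexity, the component of $\{D\geq0\}$ containing the orbit extends to $r_+$ or to $+\infty$. If it extends to $r_+$, then $D(r_+^2)>0$ because $D'(r_+^2)=-\infty$, so $\mathcal R(x_+)>0$. If it extends to $+\infty$, then $E>0$, so $\mathcal R(0)>0$. Hence, unless the orbit converges to a double zero, it turns at most once and reaches $\partial X$ with $\dot x\neq0$ at a finite parameter. By \eqref{W},
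\begin{equation}\label{vL}
|v_L|=x^{-2}(W+\dot x),\qquad |v_{\Lb}|=\mu^{-1}(W-\dot x).
\end{equation}
The first formula has a finite positive limit at an exit through $x_+$, and the second one at an exit through $0$. Thus $\varsigma$ has a finite limit.
\end{proof}

\subsection{Proof of Proposition \ref{geo}}

\emph{The unstable manifold.} Let $\beta(\xi):=g_{\Sp}(\xi,\Phi)$. Evaluating $v$ on $\widehat\Phi$ gives $\ell=aE\sin^2\theta+k\beta$, so
$$D(u)/k=(u+a^2\cos^2\theta)E/k-a\beta-\Upsilon(u).$$
The geodesic is therefore critical if and only if the line of slope $E/k$ through $(-a^2\cos^2\theta,-a\beta)$ is tangent to the graph of $\Upsilon$. The function $u\mapsto\Upsilon(u)-(u+a^2\cos^2\theta)\Upsilon'(u)$ has a positive derivative and maps $]r_+^2,+\infty[$ onto $\R$. Hence there is exactly one such tangent line. Its slope $E_*(\xi)>0$ and its contact point $x_*(\xi)\in\,]0,x_+[$ are smooth in $\xi$. For $E=kE_*(\xi)$, the line lies strictly above the graph at every other point, including $r_+^2$. We obtain
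$$W>0,\qquad \mathcal R=k^2(x-x_*)^2p(x,\xi)^2\qquad\text{on }[0,x_+],$$
with $p$ smooth and positive. Define
$$\Gamma^u:=\{E=kE_*(\xi),\ \dot x=k(x-x_*)p\}.$$
Criticality, $x_*$ and $\mathcal R$ depend only on $(E,\ell,k)$, and $(x_*,0)$ is an equilibrium of the radial motion. So $\Gamma^u$ is invariant and $x_*$ is conserved on it. On $\Gamma^u$, we have $W+\dot x>0$ for $x>0$ and $W-\dot x>0$ for $x<x_+$. By \eqref{vL}, $\Gamma^u$ is a smooth graph $\{\varsigma=\varsigma_*(x,\xi)\}$ over the whole of $[0,x_+]\times\U$.

\emph{Property 1.} Near $\Gamma^u$, the function $\mathcal I:=k^{-1}\min D$ is smooth and conserved, and it vanishes on $\Gamma^u$. At fixed $\xi$, its derivative with respect to $E/k$ is positive. Moreover \eqref{W} gives
$$(1+a^2x^2\cos^2\theta)E/k=\tfrac12(x^2e^\varsigma+\mu e^{-\varsigma})+ax^2\beta ,$$
and the $\varsigma$-derivative of the right hand side is $\dot x/k$. Thus $\partial_\varsigma\mathcal I=(x-x_*)c(x,\xi)$ on $\Gamma^u$, with $c$ smooth and positive. This defines $z$, and
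$$\mathcal I=z(x-x_*)+O(z^2).$$
The form of $\mathbf X_0$ follows from the invariance of $\Gamma^u$ and $k$, and from homogeneity in $v$. The term of order $z$ in $\mathbf X_0\mathcal I=0$ gives, on $\Gamma^u$,
\begin{equation}\label{expand}
\lambda\,(x-x_*)=\mathbf X_0(x-x_*)=A_0^x=(x-x_*)\,kp/\dot\tau .
\end{equation}
Hence $\lambda=kp/\dot\tau>0$ on $\Gamma^u$. Property 1 follows by taking $x_1<\min x_*$, $x_2>\max x_*$, and $\nu,z_1$ small.

\emph{Property 2.} Let $\psi_s$ be the flow of $A_0(\cdot,0)$, which is defined on $[0,x_+]\times\U$ for all $s\leq0$. By \eqref{expand}, backward orbits converge uniformly to the trapped set $\Gamma:=\{x=x_*\}$. At points of $\Gamma$ and for $s\geq0$, $\dr\psi_{-s}$ preserves $T\Gamma$, where it grows subexponentially by Theorem \ref{Dy}. It contracts the quotient by $T\Gamma$, again by \eqref{expand}. It therefore grows subexponentially on the whole tangent space. So for some $s_0>0$, we have $\|\dr\psi_{-s_0}\|\leq e^{\delta s_0/2}$ in a neighbourhood of $\Gamma$. It follows that $\|\dr\psi_{-s}\|\lesssim_\delta e^{\delta s/2}$ everywhere.

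Given a metric $\mathfrak g_0$, let $\mathfrak g:=\int_0^{s_1}e^{-2\delta s}\psi_{-s}^*\mathfrak g_0\,\dr s$. For $s_1$ large,
$$\mathcal L_{A_0(\cdot,0)}\mathfrak g+2\delta\mathfrak g=\mathfrak g_0-e^{-2\delta s_1}\psi_{-s_1}^*\mathfrak g_0\geq0 .$$

\emph{Property 3.} By Lemma \ref{class}, each trajectory from $\K$ either exits transversally or enters the open set $\{k>0,\ |z|<z_0/4\}$, which is forward invariant. Both alternatives persist for nearby initial points, with locally bounded times. Compactness of $\K$ gives a uniform $\tau_0$. For $z_0=z_1$, the trajectories remaining at that time form a compact subset of $\{k>0\}$, and this fixes $k_1$ and $k_2$. As $k$ is conserved, the same constants work for all later times, hence for all smaller $z_0$. \qed

\section{High order energy inequality}\label{sec3}

For functions on $\{\tau_0\leq\tau\leq\tau_*\}$, where $\tau_0\geq 0$, we introduce
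\begin{align*}
\|u\|_{j,\Lambda}&:=\sum_{l+|I|\leq j}\|e^{-\Lambda\tau}\partial_x^lZ^Iu\|_{L^2},\\
\tn u_{j,\Lambda}&:=\sum_{|I|\leq j}\|e^{-\Lambda\tau}Z^Iu\|_{L^2}+\sum_{l+|I|\leq j}\|e^{-\Lambda\tau}\partial_x^lZ^Iu\|_{L^2(x_1\leq x\leq x_2)}.
\end{align*}
The point of the next result is that $\Lambda_0$ does not depend on $j$.

\begin{Pro}\label{top}
There exists $\Lambda_0=\Lambda_0(M,a)>0$ such that, for any $j\geq0$, $\Lambda\geq\Lambda_0$ and any smooth solution of $\dr F=0$, $\dr{\star F}=J$,
\begin{align}
\tn F_{j,\Lambda}&\lesssim_{j,\Lambda}\|F\|_{C^j(\Sigma_{\tau_0})}+\tn J_{j,\Lambda},\label{top1}\\
e^{-\Lambda\tau_*}\|F\|_{H^j(\Sigma_{\tau_*})}+\|F\|_{j,\Lambda}&\lesssim_{j,\Lambda}\|F\|_{C^j(\Sigma_{\tau_0})}+\|J\|_{j,\Lambda}.\label{top2}
\end{align}
\end{Pro}

\subsection{The energy identity}

By \eqref{P1}-\eqref{P2}, both pairs $(u_1,u_2)=(\varrho,\alpha)$ and $(u_1,u_2)=(\ab,\varrho)$ solve a system
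\begin{equation}\label{pair}
Lu_1=\eb u_2+s_1,\qquad \Lb u_2=\eth u_1+s_2 .
\end{equation}
For any such system,
$$L|u_1|^2+\Lb|u_2|^2-2\Re\eb(\overline u_1u_2)=2\Re(\overline u_1s_1+\overline u_2s_2).$$
Since $|\eth\tau|\leq|a|$, \eqref{signs} shows that $\mathbf e:=L(\tau)|u_1|^2+\Lb(\tau)|u_2|^2-2\Re(\eb\tau\,\overline u_1u_2)$ is comparable to $|u_1|^2+|u_2|^2$. We multiply by a weight $\omega(x)\geq0$ and integrate over $[0,x_+]\times\U$. The boundary terms $\omega|u_1|^2$ at $x=0$ and $\omega x^2|u_2|^2$ at $x=x_+$ are nonnegative, so
\begin{equation}\label{id}
\frac{\dr}{\dr\tau}\int\omega\,\mathbf e+\int\Big((\omega\mu)'|u_1|^2-(\omega x^2)'|u_2|^2\Big)\leq2\Re\int\omega\,(\overline u_1s_1+\overline u_2s_2).
\end{equation}

\subsection{Proof of Proposition \ref{top}}

The field $T$ commutes with the equations, and
\begin{gather}
[\Omega_i,L]=2a[\Omega_i,\Omega_3],\qquad[\Omega_i,\Lb]=0,\qquad[\Omega_i,\eth]=\Omega_i(\eth\tau)\,T,\label{com}\\
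[\partial_x,L]=-\mu'\partial_x-4Ma^2T,\qquad[\partial_x,\Lb]=2x\partial_x+4MT,\qquad[\partial_x,\eth]=0.\nonumber
\end{gather}
We order the operators $P=T^n\partial_x^l\Omega^I$ lexicographically by $(n+l+|I|,\,l+|I|)$. Apply $P$ to both pairs, use \eqref{id} with $\omega=1$ and sum over all words $I$ of a given length. The following terms appear.
\begin{itemize}
\item The terms $2a[\Omega^I,\Omega_3]$ cancel in the sum, because $\operatorname{ad}\Omega_3$ is skew-symmetric on the tensor powers of $\mathfrak{so}_3$.
\item The terms $-l\mu'Pu_1$ and $2lxPu_2$ arise on the left hand sides of \eqref{pair}. Their coefficients are nonnegative by \eqref{signs}, so they can be dropped. At the horizon, this is the red-shift effect \cite{DR1}.
\item The undifferentiated coefficients of order zero contribute at most $C_0\mathbf E_P$, where $\mathbf E_P$ is the sum of the energies $\int\mathbf e$ and $C_0$ depends only on $(M,a)$.
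\item All other terms involve $J$, or $P'F$ with $P'$ preceding $P$.
\end{itemize}
Denoting by $\mathbf J_P(\tau)$ the sum of the $L^2(\Sigma_\tau)$ norms of the $PJ_i$, we obtain
$$\mathbf E_P'\leq(C_0+1)\mathbf E_P+C_P\Big(\sum_{P'<P}\mathbf E_{P'}+\mathbf J_P^2\Big).$$
Take $\Lambda_0=C_0+1$, multiply by $e^{-2\Lambda\tau}$ and integrate. An induction on $P$ gives \eqref{top2}.

If $l=0$, only operators $P'$ without $\partial_x$ occur. This proves the tangential part of \eqref{top1}. On $\{x_1\leq x\leq x_2\}$, neither $L(x)$ nor $\Lb(x)$ vanishes. There, \eqref{P1}-\eqref{P2} express $\partial_xF$ linearly in terms of $ZF$, $F$ and $J$, and an induction on $l$ gives the rest of \eqref{top1}. \qed

\section{Decay estimates for the electromagnetic field}\label{sec4}

For a function $b(\tau)\geq0$, extended by zero outside its interval of definition, let
$$\dn b:=\sum_{n\geq0}b_n+\sup_{n\geq0}\,(1+n)^{\frac34}b_n,\qquad b_n:=\sup_{[n,n+1]}b .$$
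This norm controls the $L^1$ and $L^2$ norms. Convolution with $(1+\tau)^{-3/2}$ is bounded for it, as one sees by splitting the integral at $\tau/2$. In this section, a fixed loss of derivatives is allowed.

\begin{Pro}\label{decay}
For any $m\geq1$, there is $d=d(M,a,m)\geq m$ such that the following holds. Let $F$ be a smooth solution of $\dr F=0$, $\dr{\star F}=J$ on $\{0\leq\tau\leq\tau_*\}$, let $q(\tau)$ be its charge on $\Sigma_\tau\cap\{x=0\}$, and let
$$\D:=\|F\|_{C^d(\Sigma_0)}+\sup_{0\leq\tau\leq\tau_*}e^{\nu\tau}\|J\|_{C^d(\Sigma_\tau)}.$$
Then $|q|+e^{\nu\tau}|q'|_{m}\lesssim\D$ and, for any $R>r_+$,
\begin{equation}\label{dec}
\dn{\sup_{\Sigma_\tau\cap\{r\leq R\}}|F-F_{q(\tau)}|_m}\lesssim_R\D,\qquad|\alpha|_m\lesssim\D\min(x^{-\frac34},1+\tau),\qquad|\varrho|_m+|\ab|_m\lesssim\D .
\end{equation}
\end{Pro}

When $J=0$, eliminating $\varrho$ from \eqref{P1} and from \eqref{P2} gives the Teukolsky equations for $\psi_+[F]:=\alpha/\kappa$ and $\psi_-[F]:=\ab/\kappa$,
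$$\mathbf T_+\psi_+:=(L\Lb-\eth\eb+2\overline\kappa T)\psi_+=0,\qquad\mathbf T_-\psi_-:=\big(\Lb(L+\partial_r\Delta)-\eb\eth-2\overline\kappa T\big)\psi_-=0 .$$
We need only the following consequence of the work of Millet.

\begin{Th}[{\cite[Theorem 1.1]{Mi}}]\label{Mil}
Let $|a|<M$. There is $d_0$ such that, for any $R>r_+$ and any smooth solution of $\mathbf T_\pm\psi=0$, of spin $\pm1$, with Cauchy data on $\Sigma_0$ supported in $\{r_+\leq r\leq R\}$,
$$\sup_{\Sigma_\tau\cap\{r\leq R\}}|\psi|\lesssim_R(1+\tau)^{-\frac32}\|\psi\|_{C^{d_0}(\Sigma_0)}.$$
\end{Th}

\begin{Rq}
The theorem in \cite{Mi} gives the local rate $\tau^{-1-\gamma+}$ or better, for data of finite Sobolev regularity decaying like $r^{-1-\gamma}$, $0<\gamma<1$. We take $\gamma=3/4$. Those data are posed on an asymptotically flat slice. By finite speed of propagation, our solution, extended by zero to the past for large $r$, has compactly supported data on a time translate of that slice. The linear dependence on the norm follows from the closed graph theorem.
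\end{Rq}

The plasma reaches null infinity, so we must remove the support condition. In Subsections \ref{s42}-\ref{s44}, $F$ is a smooth solution on $\{\tau\geq0\}$ with \emph{$J=0$ and zero charge}. We write $\D_0:=\|F\|_{C^d(\Sigma_0)}$, where $d$ is large enough in terms of $d_0$ and of the number of derivatives being estimated.

\subsection{Weighted energy estimates near null infinity}

The next lemma is the $r^p$-weighted estimate of Dafermos-Rodnianski \cite{DR2}, with $p=2-\gamma$. For Maxwell fields in Minkowski space, see \cite{Ya}.

\begin{Lem}\label{rp}
Let $x_0>0$ be small, $\gamma\in\{\frac12,1\}$ and $j\geq0$. Any smooth source-free solution on $\{x\leq2x_0\}$ satisfies, for $\tau_1\leq\tau_2$,
\begin{multline*}
\int_{\Sigma_{\tau_2}\cap\{x\leq x_0\}}x^\gamma|(\alpha,\varrho)|_j^2+\int_{\tau_1}^{\tau_2}\!\!\int_{x\leq x_0}\big(x^{\gamma-1}|\varrho|_j^2+x^{\gamma+1}|\alpha|_j^2\big)\\
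\lesssim_j\int_{\Sigma_{\tau_1}\cap\{x\leq2x_0\}}x^\gamma|(\alpha,\varrho)|_j^2+\int_{\tau_1}^{\tau_2}\!\!\int_{x_0\leq x\leq2x_0}|(\alpha,\varrho)|_j^2 .
\end{multline*}
\end{Lem}

\begin{proof}
Apply \eqref{id} to $(\varrho,\alpha)$ with $\omega=\chi x^\gamma$, where $\chi=1$ for $x\leq x_0$ and $\chi=0$ for $x\geq2x_0$. Here $s_1=O(x)\alpha$ and $s_2=-(2x+O(x^2))\alpha$. Up to terms containing $\chi'$, the bulk is $\chi$ times
$$(\gamma+O(x))x^{\gamma-1}|\varrho|^2+(2-\gamma+O(x))x^{\gamma+1}|\alpha|^2+O(x^{\gamma+1})|\alpha||\varrho|.$$
It is coercive for small $x_0$, which proves the case $j=0$.

Next commute with $P=T^n\Omega^I$, as in Section \ref{sec3}. By \eqref{com} and $Z(\kappa^{-1})=O(x^2)$, the new errors are bounded by
$$x^\gamma|P\varrho||P'\alpha|+x^\gamma|P\alpha||P'\varrho|+x^{\gamma+2}|P\alpha||P'\alpha|,\qquad P'<P .$$
Since $x^\gamma=x^{\frac{\gamma-1}2}x^{\frac{\gamma+1}2}$, we conclude by Young's inequality and induction on $P$.
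\end{proof}

\subsection{An auxiliary field without trapping}\label{s42}

\begin{Lem}\label{flat}
There exist $R_0=R_0(M,a)$ and a source-free Maxwell field $F^\flat$ on $\{\tau\geq0,\ r\geq3R_0\}$, equal to $F$ on $\Sigma_0\cap\{r\geq4R_0\}$, such that for all $j$ and $R$,
$$\dn{\|F^\flat\|_{C^j(\Sigma_\tau\cap\{3R_0\leq r\leq R\})}}\lesssim_{j,R}\D_0 .$$
\end{Lem}

\begin{proof}
\emph{Construction.} Let $g_0$ be the Minkowski metric with polar coordinates $(t,r,\theta,\phi)$. Set $g^\flat:=g_0+\chi(r/R_0)(g-g_0)$ on $\R^{1+3}$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,+\infty[$. In Cartesian coordinates, $g^\flat-g_0=O(r^{-1})$ and $\partial g^\flat=O(r^{-2})$, uniformly in $R_0$ and with support in $\{r\geq R_0\}$. For $R_0$ large, $T$ is a timelike Killing field of $g^\flat$.

Write $\tau=t-H(r)$. In this proof we modify $\tau$ for $r\leq3R_0$, by multiplying $H'$ by a cutoff function vanishing for $r\leq2R_0$. The new $\dr\tau$ is a convex combination of $\dr t$ and of the old one, so it is timelike.

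A two-form is determined along a spacelike slice by its pull-back and that of its dual. For $F$ on $\Sigma_0\cap\{r\geq3R_0\}$, these two forms are closed and have zero integral on the spheres. We obtain primitives by integrating in $x$ from $0$ and solving a Hodge system on the sphere $x=0$. Cutting off the primitives gives data on $\R^3$ which satisfy the constraints, agree with $F$ for $r\geq4R_0$, and are bounded by $\D_0$. Let $F^\flat$ be the corresponding solution for the metric $g^\flat$.

\emph{Integrated decay.} Let $Q$ be the energy-momentum tensor of $F^\flat$, $|F^\flat|_e$ its Euclidean norm, and $\mathbf E(\tau)$ its $T$-energy on $\Sigma_\tau$, which is nonincreasing. Consider the Lipschitz multiplier
$$Y:=3T+\zeta(r)\partial_r,\qquad\zeta:=\frac{r}{R_0+r},$$
with $\partial_r$ taken in the coordinates $(t,r,\theta,\phi)$. For the metric $g_0$, split $|F^\flat|_e^2=|F_\parallel|^2+|F_\perp|^2$ into the radial and transverse parts of the electric and magnetic fields. As $\zeta/r\geq\zeta'$,
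$$Q^{\mu\beta}\nabla_\mu Y_\beta=\frac{\zeta'}2|F_\perp|^2+\Big(\frac\zeta r-\frac{\zeta'}2\Big)|F_\parallel|^2\geq\frac{R_0}{2(R_0+r)^2}|F^\flat|_e^2 .$$
For $g^\flat$ there is an error $O(r^{-2})|F^\flat|_e^2$ supported in $\{r\geq R_0\}$, which is absorbed if $R_0$ is large. Moreover $Y-T$ and $5T-Y$ are future timelike. The divergence theorem then yields
\begin{equation}\label{iled}
\int_{\tau\geq\tau_1}(1+r)^{-2}|F^\flat|_e^2\,\mathrm{vol}_{g_0}\lesssim\mathbf E(\tau_1).
\end{equation}

\emph{Decay of the energy.} Fix $x_0\leq(10R_0)^{-1}$ as in Lemma \ref{rp}, and let $\alpha,\varrho,\ab$ now refer to $F^\flat$. Since $|\ab|\lesssim r|F^\flat|_e$, the left hand side of \eqref{iled} controls $\int_{\tau_1}^\infty\int_{x\leq x_0}|\ab|^2$, as well as the $L^2$ norm on any region of bounded $r$.

The energy flux is conformally invariant. By \eqref{LL}, $T$ is a multiple of $\Lb$ up to $O(x^2)\partial_x$, and $Q(\Lb,\cdot)$ involves only $\ab$ and $\varrho$. Hence
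$$\mathbf E(\tau)\lesssim\int_{\Sigma_\tau\cap\{x\leq x_0\}}\big(x^2|\alpha|^2+|\varrho|^2+|\ab|^2\big)+\|F^\flat\|^2_{L^2(\Sigma_\tau\cap\{r\leq1/x_0\})},$$
the last norm being Euclidean. Set $\mathcal E_\gamma:=\mathbf E+\int_{\Sigma_\tau\cap\{x\leq x_0\}}x^\gamma|(\alpha,\varrho)|^2$. Lemma \ref{rp} and \eqref{iled} give
$$\mathcal E_\gamma(\tau_2)+\int_{\tau_1}^{\tau_2}\mathcal E_{\gamma+1}\,\dr\tau\lesssim\mathcal E_\gamma(\tau_1),\qquad\gamma\in\{\tfrac12,1\}.$$
By the case $\gamma=\frac12$, there are $t_n\in[2^n,2^{n+1}]$ with $\mathcal E_{3/2}(t_n)\lesssim2^{-n}\D_0^2$. As $\mathcal E_1^2\leq\mathcal E_{1/2}\mathcal E_{3/2}$, we get $\mathcal E_1(t_n)\lesssim2^{-n/2}\D_0^2$. The case $\gamma=1$ and the monotonicity of $\mathbf E$ now give $\mathbf E(\tau)\lesssim(1+\tau)^{-3/2}\D_0^2$.

The same holds for the fields $\mathcal L_T^iF^\flat$. Since $T$ is timelike, the Maxwell equations are elliptic modulo $T$-derivatives. Let $b(\tau)$ be the $C^j$ norm in the statement. Interior elliptic estimates, Sobolev's inequality and \eqref{iled} give $\sum_{n\geq n_0}b_n^2\lesssim(1+n_0)^{-3/2}\D_0^2$. We conclude by the Cauchy-Schwarz inequality on dyadic blocks.
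\end{proof}

\subsection{Local decay}\label{s43}

\begin{Lem}\label{loc}
For all $j\geq0$ and $0<x_0<x_+$, we have $\dn{\sup_{\Sigma_\tau\cap\{x\geq x_0\}}|F|_j}\lesssim_{j,x_0}\D_0$.
\end{Lem}

\begin{proof}
Let us say that a quantity \emph{decays} on a region if its supremum over the slices of that region has norm $\dn{\cdot}\lesssim\D_0$.

\emph{The extreme components.} Let $\chi(r)=0$ for $r\leq4R_0$ and $\chi(r)=1$ for $r\geq5R_0$. The function $\psi:=\psi_\pm[F]-\chi\psi_\pm[F^\flat]$ has Cauchy data supported in $\{r\leq5R_0\}$, and
$$\mathbf T_\pm\psi=-[\mathbf T_\pm,\chi]\psi_\pm[F^\flat].$$
This source is supported in $\{4R_0\leq r\leq5R_0\}$ and decays with its derivatives, by Lemma \ref{flat}. By Theorem \ref{Mil} and Duhamel's formula, $\psi$ decays for bounded $r$.

The operator $\mathbf T_\pm$ commutes with $T$, $\Phi$ and its angular part $\mathbf S_\pm$, where $\mathbf S_+=\eth\eb-2ia\cos\theta\,T$ and $\mathbf S_-=\eb\eth+2ia\cos\theta\,T$. So all the functions $T^{n_1}\Phi^{n_2}\mathbf S_\pm^{n_3}\psi$ decay. Now $\mathbf S_\pm$ is the spin-weighted Laplacian of $\Sp$ plus a combination of $T^2$, $T\Phi$, $T$ and $1$ with smooth coefficients. By elliptic regularity on $\Sp$ and induction on $n$, these functions decay in $H^{2n}(\Sp)$ for every $n$. Together with Lemma \ref{flat}, this shows that $|\alpha|_j$ and $|\ab|_j$ decay for bounded $r$.

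\emph{The middle component.} Near $x=x_0$ we have $G(\dr x,\dr x)>0$, so $\mathbf T_\pm-C(T^2+\sum_i\Omega_i^2)$ is elliptic there for $C$ large. By interior regularity, all derivatives of $\alpha$ and $\ab$ decay on $\{x=x_0\}$; bounded times are covered by Proposition \ref{top}. Equations \eqref{P1}-\eqref{P2} give $L\varrho$, $\Lb\varrho$, $\eth\varrho$ and $\eb\varrho$. Hence $\dr\varrho$ decays on $\{x=x_0\}$, with its derivatives.

Let $q$ be the value of $\varrho$ at one point of the sphere $S=\Sigma_\tau\cap\{x=x_0\}$. The form $F-F_q$ has charge $-q$, so
$$|q|\lesssim\sup_S|F-F_q|\lesssim\sup_S\big(|\alpha|+|\ab|+|\dr\varrho|\big).$$
Thus $|\varrho|_j$ decays on $\{x=x_0\}$. Finally, the backward integral curve of $\Lb$ from a point of $\{x\geq x_0\}$ meets $\{x=x_0\}$ or $\Sigma_0$ within a bounded time. As $[\Lb,Z]=0$, we conclude by integrating the equation for $\Lb\varrho$.
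\end{proof}

\subsection{Pointwise bounds near null infinity}\label{s44}

\begin{Lem}\label{far}
For all $j\geq 0$, we have $|\alpha|_j\lesssim\D_0\min(x^{-3/4},1+\tau)$ and $|\varrho|_j+|\ab|_j\lesssim\D_0$.
\end{Lem}

\begin{proof}
By Lemma \ref{loc}, we may assume $0<x\leq x_0$, with $x_0$ as in Lemma \ref{rp}. The first equation in \eqref{P1} gives $|\partial_x\varrho|_j\lesssim|(\alpha,\varrho)|_{j+1}$. Integrating $\partial_x(x^{1/2}|Z^I\varrho|^2)$ and using Sobolev's inequality on $\U$, we find
$$b(\tau)^2:=\sup_{\Sigma_\tau\cap\{x\leq x_0\}}x^{\frac12}|\varrho|_{j+1}^2\lesssim\int_{\Sigma_\tau\cap\{x\leq x_0\}}\big(x^{-\frac12}|\varrho|_{j+4}^2+x^{\frac32}|\alpha|_{j+4}^2\big).$$
So $\|b\|_{L^2}\lesssim\D_0$, by Lemma \ref{rp} with $\gamma=\frac12$ and Lemma \ref{loc}.

We integrate $\Lb Z^I(\kappa^{-2}\alpha)=Z^I(\kappa^{-2}\eth\varrho)$ backwards from $(\tau,x)$ to $\Sigma_0$. Along this curve, $x'\leq x$ and $\dr\tau'\sim x'^{-2}\dr x'$. Hence
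$$x^2|\alpha|_j\lesssim x^2\D_0+\int_0^\tau x'^{\frac74}b(\tau')\,\dr\tau'\lesssim x^2\D_0+\D_0\Big(\int_0^xx'^{\frac32}\dr x'\Big)^{\frac12}\lesssim x^{\frac54}\D_0 .$$
Next we integrate the equation for $L\varrho$, and then the one for $L\ab$, backwards to $\{x=x_0\}$ or $\Sigma_0$. Since $L(x)\sim-1$ and $x^{-3/4}$ is integrable, Gr\"onwall's inequality gives $|\varrho|_j+|\ab|_j\lesssim\D_0$ for all $j$. Using this bound on $\varrho$ in the integral along $\Lb$ gives $|\alpha|_j\lesssim(1+\tau)\D_0$.
\end{proof}

\subsection{Proof of Proposition \ref{decay}}

By Stokes' theorem on $\{x=0\}$, $q'(\tau)$ is a multiple of the integral of $\iota_TJ$ over $\Sigma_\tau\cap\{x=0\}$. This gives the bounds on $q$.

Let $U[F](\tau)$ be the pair formed by the pull-backs of $F$ and $\star F$ to $\Sigma_\tau$. By Cartan's formula, the Maxwell equations read
$$\partial_\tau U=\mathcal AU+(0,\iota_TJ|_{\Sigma_\tau}),\qquad\dr U=(0,J|_{\Sigma_\tau}),$$
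where $\mathcal A$ is a stationary first order operator with values in pairs of exact forms, and $\mathcal AU[F_q]=0$. The form $\Theta:=\int_0^x\iota_{\partial_x}J|_{\Sigma_\tau}\,\dr x'$ vanishes at $x=0$ and satisfies $\dr\Theta=J|_{\Sigma_\tau}$. So
$$\widetilde U:=U[F]-U[F_{q(\tau)}]-(0,\Theta)$$
is closed and has zero charge, hence is exact. The same is then true of $\mathcal S:=\partial_\tau\widetilde U-\mathcal A\widetilde U$. Moreover $\mathcal S$ is a linear expression in $J$, $q'$, $\Theta$ and the first derivatives of $\Theta$, so $\|\mathcal S\|_{C^{d-1}(\Sigma_\tau)}\lesssim\D e^{-\nu\tau}$. Duhamel's formula
$$\widetilde U(\tau)=e^{\tau\mathcal A}\widetilde U(0)+\int_0^\tau e^{(\tau-s)\mathcal A}\mathcal S(s)\,\dr s$$
writes $\widetilde U$ as a superposition of source-free solutions of zero charge. We apply Lemmas \ref{loc} and \ref{far} to each of them. The form $\Theta$, and the terms created when $T$ falls on the upper limit of the integral, are $O(\D e^{-\nu\tau})$. This proves \eqref{dec}. \qed

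\section{Estimates for the velocity averages}\label{sec5}

We fix once and for all
$$\Lambda:=\Lambda_0+\sup|\operatorname{div}A_0(\cdot,0)|+3,$$
where the divergence refers to the product of $\dr x$ and the Haar measure. This constant depends only on $(M,a)$. In this section $F$ is a given smooth two-form, which need not solve the Maxwell equations.

\begin{Pro}\label{vlasov}
Let $N\geq2$ and $0<k_1<k_2$. There exists $z_0\in\,]0,z_1]$ such that the following holds for all $\tau_0\geq0$ and $\tau_*\geq\tau_0+1$. Assume that $\|F\|_{C^N(\Sigma_{\tau_0})}\leq1$ and that, on $\{\tau_0\leq\tau\leq\tau_*\}$,
\begin{equation}\label{H}
|F|_1\leq z_0x^{-\frac34},\quad|F|\leq1+\tau,\quad\sup_{x_1\leq x\leq x_2}|\partial_xF|\leq z_0,\quad\int_{\tau_0}^{\tau_*}\sup_{\Sigma_\tau\cap\{x\geq x_1\}}(|\alpha|+|\ab|)\,\dr\tau\leq z_0 .
\end{equation}
Let $f$ be the solution of $\mathbf X_Ff=0$ obtained by transporting smooth data $f(\tau_0)$ supported in $\{k_1\leq k\leq k_2,\ |z|\leq z_0/2\}$, and let $\epsilon_f:=\|f(\tau_0)\|_{C^N}$. Then $f$ is supported in $\{k_1/2\leq k\leq2k_2,\ |z|\leq z_1\}$. For any $w\in C^\infty(\Pm)$, the average $\rho:=\int_\Pm fw\,\dr\mu_\Pm$ satisfies
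\begin{align}
|\rho|&\lesssim\epsilon_f\,e^{-2\nu(\tau-\tau_0)},\label{a}\\
\tn\rho_{N,\Lambda}&\lesssim\epsilon_f\big(1+\tn F_{N,\Lambda}\big),\label{b}\\
\|\rho\|_{j+1,\Lambda''}&\lesssim_{\Lambda',\Lambda''}\epsilon_f\big(1+\tn F_{N,\Lambda}+\|F\|_{j,\Lambda'}\big),\qquad0\leq j<N,\quad\Lambda\leq\Lambda'<\Lambda''.\label{c}
\end{align}
\end{Pro}

\begin{Rq}
We have no uniform bound on $\partial_xF$ near $\partial X$. This is why the norm in \eqref{b} contains only tangential derivatives there. The others are recovered in \eqref{c}, whose right hand side contains one transversal derivative less than the left hand side.
\end{Rq}

\subsection{Invariant graphs}

Let $y=(x,\xi,k)$. On $\{|z|\leq z_1\}$, we have $\mathbf X_F=\partial_\tau+A\cdot\partial_y+B\partial_z$, with
$$A=A_0(y,z)+A_1(y,z)F,\qquad B=-\lambda(y,z)z+B_1(y,z)F .$$
The Lorentz force acts only on $v$, so $A^x=A_0^x$. We multiply $A_1$ and $B_1$ by a function of $k$ supported in $]k_1/4,4k_2[$ and equal to $1$ on $[k_1/2,2k_2]$. As $A_0$ and $\lambda$ do not depend on $k$, we can then view $k$ as a point of the circle $\mathbb T:=\R/5k_2\mathbb Z$. Thus $y$ lies in the compact manifold $[0,x_+]\times\U\times\mathbb T$. A graph $\{z=h(\tau,y)\}$ is invariant under the modified flow if and only if
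\begin{equation}\label{h}
\partial_\tau h+A(y,h,F)\cdot\partial_yh=B(y,h,F).
\end{equation}
We call $\{x_1\leq x\leq x_2\}$ the \emph{central region}, and $\{x\leq x_1\}$, $\{x\geq x_2\}$ the \emph{collars}. By Proposition \ref{geo}, characteristics never enter the central region, and they cross the collars outwards in bounded time. No boundary condition is needed.

In a collar we divide \eqref{h} by $A_0^x$ and use $x$ as the evolution variable,
\begin{equation}\label{hx}
\partial_xh+A'(y,h,F)\cdot\partial'h=B'(y,h,F),\qquad\partial':=(T,\Omega_1,\Omega_2,\Omega_3,\partial_k).
\end{equation}
The coefficients are smooth and affine in $F$, and $B'(y,0,0)=0$.

Until Subsection \ref{s54}, we consider smooth solutions of \eqref{h} with
\begin{equation}\label{hdata}
\|h(\tau_0,\cdot)\|_{C^N}\lesssim z_0,
\end{equation}
and all constants are independent of $z_0$ and $\tau_0$. Take $\delta:=\min(\nu,1/N)$ in Proposition \ref{geo}. Norms of tensors and covariant derivatives $\nabla$ in $(\tau,y)$ refer to $\dr\tau^2+\mathfrak g+\dr k^2$. Let $V:=\partial_\tau+A_0(y,0)\cdot\partial_y$. By the choice of $\mathfrak g$, any covariant tensor $u$ of rank $n$ satisfies
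\begin{equation}\label{lie}
V|u|^2\leq2\langle\mathcal L_Vu,u\rangle+2n\delta|u|^2 .
\end{equation}
We write \eqref{h} as
$$(V+\widetilde A)h=-\lambda(y,0)h+\widetilde B,$$
where $\widetilde A$ and $\widetilde B$ are smooth functions of $(y,h,F)$, affine in $F$, with $\widetilde A=O(|h|+|F|)$ and $\widetilde B=O(h^2+|F|)$.

\subsection{Pointwise estimates}

\begin{Lem}\label{C1}
If $z_0$ is small enough, $h$ exists on $[\tau_0,\tau_*]$. It satisfies $|h|+|\dr h|\lesssim z_0$ in the central region and $|h|+|\partial'h|\lesssim z_0$ in the collars. Any two such solutions satisfy $|h^0-h^1|\lesssim e^{-2\nu(\tau-\tau_0)}$.
\end{Lem}

\begin{proof}
We first argue on an interval where $h$ exists and $|h|\leq z_1$. In the central region, $\lambda\geq3\nu$ and \eqref{H} give $|h|\lesssim z_0$ along characteristics. We differentiate \eqref{h} and use \eqref{lie} with $n=1$. Since $|\nabla\widetilde A|\lesssim z_0+|\dr h|$ and $\delta\leq\nu$,
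$$(V+\widetilde A)|\dr h|\leq\big(-2\nu+C(z_0+|\dr h|)\big)|\dr h|+Cz_0 .$$
Initially $|\dr h|\lesssim z_0$, by \eqref{hdata} and \eqref{h}. A continuity argument propagates this bound.

In a collar, let $\phi:=|h|+|\partial'h|$. As long as $\phi\leq1$, \eqref{hx} and \eqref{H} give along characteristics
$$\Big|\frac{\dr\phi}{\dr x}\Big|\lesssim(1+z_0x^{-\frac34})\phi+z_0x^{-\frac34}.$$
These characteristics start on the boundary of the central region or at $\tau=\tau_0$. So $\phi\lesssim z_0$ by Gr\"onwall's inequality. Then \eqref{hx} and $|F|\leq1+\tau$ bound $\partial_xh$. Hence $h$ stays bounded in $C^1$ with $|h|<z_1$, and the method of characteristics continues it up to $\tau_*$.

For the last claim, let $\widetilde A^0$ be the field associated with $h^0$. Subtracting the two equations gives, in the central region,
$$(V+\widetilde A^0)(h^0-h^1)=\big(-\lambda(y,0)+O(z_0)\big)(h^0-h^1),$$
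and the coefficient is at most $-2\nu$. In a collar, subtracting the equations \eqref{hx} gives a linear equation whose coefficient is $O(1+z_0x^{-3/4})$. So $|h^0-h^1|$ grows at most by a bounded factor during the crossing, which takes a bounded time.
\end{proof}

\subsection{High order estimates}

We split $[\tau_0,\tau_*]$ into intervals of length between $1$ and $2$. On the corresponding slabs, Moser's product, composition and commutator inequalities \cite[Chapter 13]{Ta} hold with uniform constants. The weight $e^{-\Lambda\tau}$ varies by a bounded factor on each slab, so they also hold for the weighted norms. For $h$, the norms of Section \ref{sec3} are defined with $\partial'$ in place of $Z$ and include an integration in $k$.

\begin{Lem}\label{HN}
If $z_0$ is small enough, then $\tn h_{N,\Lambda}\lesssim1+\tn F_{N,\Lambda}$.
\end{Lem}

\begin{proof}
By \eqref{h}, \eqref{hdata} and $\|F\|_{C^N(\Sigma_{\tau_0})}\leq1$, all derivatives of $h$ of order at most $N$ are bounded at $\tau=\tau_0$.

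\emph{The central region.} Let $\|\cdot\|_j$ be the $H^j$ norm in $(\tau,y)$ on this region, with the weight $e^{-\Lambda\tau}$. The difference $\mathcal L_V\nabla^Nh-\nabla^NVh$ contains at most $N-1$ derivatives of $h$. By \eqref{lie}, $N\delta\leq1$ and $\lambda>0$,
\begin{equation}\label{point}
(V+\widetilde A)|\nabla^Nh|^2\leq2|\nabla^Nh|^2+C\,\mathrm{Err}\cdot|\nabla^Nh|,
\end{equation}
where
$$\mathrm{Err}:=\sum_{j<N}|\nabla^jh|+|\nabla^N\widetilde B|+\big|[\nabla^N,\nabla_{\widetilde A}]h\big| .$$
By Lemma \ref{C1} and \eqref{H}, $h$, $F$ and $\widetilde A$ are $O(z_0)$ in $C^1$. Moser's inequalities give
\begin{gather*}
\|\widetilde A\|_N\lesssim\|h\|_N+\|F\|_N,\qquad\|\widetilde B\|_N\lesssim z_0\|h\|_N+\|F\|_N,\\
\big\|[\nabla^N,\nabla_{\widetilde A}]h\big\|_0\lesssim\|\widetilde A\|_{C^1}\|h\|_N+\|h\|_{C^1}\|\widetilde A\|_N\lesssim z_0\big(\|h\|_N+\|F\|_N\big).
\end{gather*}
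We multiply \eqref{point} by $e^{-2\Lambda\tau}$ and integrate. We use the fixed product measure rather than the volume form of $\mathfrak g$, which depends on $N$. For small $z_0$, the definition of $\Lambda$ gives $2\Lambda-\operatorname{div}(V+\widetilde A)-2\geq1$. The fluxes through $\tau=\tau_*$, $x=x_1$ and $x=x_2$ are nonnegative, and the last two are coercive. Hence
$$\|\nabla^Nh\|_0+\sum_{i=1,2}\|e^{-\Lambda\tau}\nabla^Nh\|_{L^2(x=x_i)}\lesssim1+\|h\|_{N-1}+z_0\|h\|_N+\|F\|_N .$$
We interpolate $\|h\|_{N-1}$ between $\|h\|_N$ and $\|h\|_0\lesssim1$. For small $z_0$, we deduce that $\|h\|_N$ and the traces at $x_1$ and $x_2$ of all derivatives of order at most $N$ are $O(1+\|F\|_N)$.

\emph{The collars.} For $u=h$ or $u=F$, let $\mathbf n_u(x)^2:=\sum_{|I|\leq N}\|e^{-\Lambda\tau}\partial'^Iu(x,\cdot)\|_{L^2}^2$. We apply Moser's inequalities at fixed $x$. Since $|h|+|\partial'h|\leq1$ and $A',B'$ are affine in $F$,
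$$\sum_{|I|\leq N}\Big\|e^{-\Lambda\tau}\big(\partial'^IB'-[\partial'^I,A'\cdot\partial']h\big)\Big\|_{L^2}\lesssim(1+x^{-\frac34})(1+\mathbf n_h)+\mathbf n_F,$$
and the divergence of $A'$ is $O(1+x^{-3/4})$. Let $s:=|x-x_i|$ be the distance to the central region. In the energy identity for \eqref{hx}, the flux through $\tau=\tau_*$ has a good sign and the flux through $\tau=\tau_0$ is bounded. Therefore
$$\frac{\dr}{\dr s}\mathbf n_h^2\lesssim(1+x^{-\frac34})(1+\mathbf n_h^2)+\mathbf n_F^2 .$$
Gr\"onwall's inequality and the trace bound give $\sup_x\mathbf n_h\lesssim1+\tn F_{N,\Lambda}$.
\end{proof}

\begin{Lem}\label{trans}
For $0\leq j<N$ and $\Lambda\leq\Lambda'<\Lambda''$, we have $\|h\|_{j+1,\Lambda''}\lesssim_{\Lambda',\Lambda''}1+\tn F_{N,\Lambda}+\|F\|_{j,\Lambda'}$.
\end{Lem}

\begin{proof}
By Lemma \ref{HN}, only the collars remain. We work with unweighted norms on a slab of a collar, located at times $\tau\sim n$. By \eqref{hx}, $\partial_xh$ is affine in $F$, with coefficients which are smooth functions of the bounded quantities $(y,h,\partial'h)$. As $|F|\lesssim1+n$, Moser's inequalities give
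$$\|h\|_{H^{j+1}}\lesssim(1+n)\big(1+\|h\|_{H^j}+\|\partial'h\|_{H^j}\big)+\|F\|_{H^j}.$$
The right hand side contains at most $j$ derivatives of $h$ in $x$. For $0<\vartheta\leq1$, we have the anisotropic interpolation inequality
$$\|h\|_{H^j}+\|\partial'h\|_{H^j}\leq\vartheta\|h\|_{H^{j+1}}+C\vartheta^{-j}\sum_{|I|\leq j+1}\|\partial'^Ih\|_{L^2}.$$
It follows from Young's inequality on the Fourier side, after extension by reflection in $x$ and $\tau$. Taking for $\vartheta$ a small multiple of $(1+n)^{-1}$, we get
$$\|h\|_{H^{j+1}}\lesssim(1+n)^{j+1}\Big(1+\sum_{|I|\leq N}\|\partial'^Ih\|_{L^2}\Big)+\|F\|_{H^j}.$$
We sum the squares over the slabs with the weights $e^{-2\Lambda''n}$ and apply Lemma \ref{HN}. The powers of $n$ are absorbed because $\Lambda''>\Lambda$.
\end{proof}

\subsection{Proof of Proposition \ref{vlasov}}\label{s54}

We may assume $\epsilon_f>0$. Let $\eta:=\epsilon_f/z_0$ and
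$$\zeta^0(y,z):=z,\qquad\zeta^1(y,z):=z+\eta^{-1}f(\tau_0,y,z).$$
For small $z_0$, both functions are increasing diffeomorphisms of $[-z_0,z_0]$ in the variable $z$. For $|\sigma|\leq z_0$ and $i\in\{0,1\}$, let $h_\sigma^i$ be the solution of \eqref{h} whose data are defined by $\zeta^i(y,h_\sigma^i(\tau_0,y))=\sigma$. By the implicit function theorem, \eqref{hdata} holds uniformly in $\sigma$. Moreover $h^0_{\pm z_0}=h^1_{\pm z_0}$. We claim that
\begin{equation}\label{bag}
f(\tau,y,z)=\eta\int_{-z_0}^{z_0}\Big(\mathbf 1_{z<h_\sigma^0(\tau,y)}-\mathbf 1_{z<h_\sigma^1(\tau,y)}\Big)\dr\sigma .
\end{equation}

At $\tau=\tau_0$, the condition $z<h^i_\sigma$ means $\zeta^i<\sigma$. So the right hand side equals $\eta(\zeta^1-\zeta^0)=f(\tau_0)$. Trajectories of the modified flow cannot cross an invariant graph. Hence the right hand side is supported between the graphs $h^0_{\pm z_0}$, where $|z|\leq z_1$, and it is constant along these trajectories.

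It remains to check that the trajectories issued from the support of $f(\tau_0)$ do not see the cutoff in $k$. We have
$$G(v,\cdot)=-\tfrac12(v_{\Lb}L+v_L\Lb)+k\,\widehat\xi ,$$
and $k$ is conserved by the geodesic flow. Therefore
$$\mathbf X_Fk=\frac{F(\widehat\xi,G(v,\cdot))}{\dot\tau}=-\frac{v_{\Lb}F(\widehat\xi,L)+v_LF(\widehat\xi,\Lb)}{2\dot\tau}=O(|\alpha|+|\ab|).$$
The component $\varrho$, which does not decay, is absent from this expression. By \eqref{H}, the total variation of $k$ along a trajectory is $O(z_0)$ in $\{x\geq x_1\}$, and $O(z_0\int_0^{x_1}x^{-3/4}\dr x)$ in $\{x\leq x_1\}$. For small $z_0$, $k$ stays in $[k_1/2,2k_2]$. This proves \eqref{bag} and the statement on the support.

We now fix $z_0$. Over a point of $X$, the fibre of $\Pm\cap\{k>0\}$ has coordinates $(\xi,k,z)$, with $\xi$ on a circle. On the support of $f$, we can write $w\,\dr\mu_\Pm=\partial_z\Psi(y,z)\,\dr\xi\,\dr k\,\dr z$, where $\Psi$ is smooth, supported in $\{k_1/4<k<4k_2\}$, and $\Psi(y,0)=0$. Integrating \eqref{bag} in $z$ gives
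\begin{equation}\label{rho}
\rho=\eta\int_{-z_0}^{z_0}\iint\Big(\Psi(y,h_\sigma^0)-\Psi(y,h_\sigma^1)\Big)\dr\xi\,\dr k\,\dr\sigma .
\end{equation}
Estimate \eqref{a} follows from the last claim of Lemma \ref{C1}. Integration over the circle commutes with $\partial_x$ and $Z$. As $h$ is bounded, Moser's composition inequality gives
$$\tn{\Psi(y,h)}_{N,\Lambda}\lesssim\tn h_{N,\Lambda},\qquad\|\Psi(y,h)\|_{j+1,\Lambda''}\lesssim\|h\|_{j+1,\Lambda''}.$$
So \eqref{b} and \eqref{c} follow from \eqref{rho} and Lemmas \ref{HN}-\ref{trans}. \qed

\section{Proof of Theorem \ref{main}}\label{sec6}

We first recall the local theory. As long as the support of $f$ stays in a compact subset of $\Pm$, the evolution equations consist of a transport equation and a symmetric hyperbolic system with smooth coefficients. They propagate the constraints, since $\dr J[f]=0$. The boundary plays no role, because $\{\tau\geq0\}$ lies in the domain of dependence of $\Sigma_0$ after a smooth extension of $G$ across $\partial X$. The usual energy method then gives the following facts.
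\begin{itemize}
\item Any initial data set has a unique smooth solution on a maximal interval $[0,\tau_{\max}[$.
\item If $\tau_{\max}<+\infty$, then $F$ is unbounded in $C^1$ or the support of $f$ leaves every compact subset of $\Pm$. Otherwise $f$ would be bounded in $C^1$ by the method of characteristics, and Moser's inequalities would bound all Sobolev norms.
\item Given $\K$, $\tau_0$ and $N$, if the $C^{N+4}$ norm $\epsilon$ of the data is small, then $\tau_{\max}>\tau_0+1$ and $(f,F)$ is $O(\epsilon)$ in $C^N$ on $\{\tau\leq\tau_0+1\}$.
\end{itemize}

\paragraph{Choice of the constants.} The constants $\nu$ and $\Lambda$ depend only on $(M,a)$. Given $m$, let $d$ be as in Proposition \ref{decay}. Choose $N$ so large that
\begin{equation}\label{N}
\vartheta:=\frac{d+3}N\quad\text{satisfies}\quad-2\nu(1-\vartheta)+(\Lambda+1)\vartheta\leq-\nu,
\end{equation}
and set $N_m:=N+4$. Given $\K$, take $k_1,k_2$ from Proposition \ref{geo}, then $z_0$ from Proposition \ref{vlasov}, and then $\tau_0$ from Proposition \ref{geo}.

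For small $\epsilon$, the trajectories of $\mathbf X_F$ issued from $\K$ are uniformly close to those of $\mathbf X_0$ on $[0,\tau_0]$. By compactness, $f(\tau_0)$ is then supported in $\{k_1\leq k\leq k_2,\ |z|\leq z_0/2\}$. Moreover $\epsilon_f+\|F\|_{C^N(\Sigma_{\tau_0})}\lesssim\epsilon$.

\paragraph{The bootstrap assumption.} We may assume $\epsilon>0$. Write $J=J[f]$, and let $\tau_*\in[\tau_0+1,\tau_{\max}[$ be such that
\begin{equation}\label{boot}
\forall\,\tau\in[0,\tau_*],\qquad\|J\|_{C^d(\Sigma_\tau)}\leq\sqrt\epsilon\,e^{-\nu\tau}.
\end{equation}
This holds for $\tau_*=\tau_0+1$ if $\epsilon$ is small. Proposition \ref{decay} applies with $\D\lesssim\sqrt\epsilon$. In the central region, $|\partial_xF|\lesssim|F|_1+|J|$ by \eqref{P1}-\eqref{P2}. The extreme components of $F_{q(\tau)}$ vanish. Hence \eqref{H} holds for small $\epsilon$, and Proposition \ref{vlasov} applies to the components of $J$.

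\paragraph{The high order norms.} By \eqref{top1} and \eqref{b},
$$\tn F_{N,\Lambda}\lesssim\epsilon+\epsilon\,\tn F_{N,\Lambda}.$$
The left hand side is finite, so $\tn F_{N,\Lambda}\lesssim\epsilon$ for small $\epsilon$. Let $\Lambda^{(j)}:=\Lambda+j/N$. We have just bounded $\|F\|_{0,\Lambda^{(0)}}$. If $\|F\|_{j,\Lambda^{(j)}}\lesssim\epsilon$ for some $j<N$, then \eqref{c} gives $\|J\|_{j+1,\Lambda^{(j+1)}}\lesssim\epsilon$, and \eqref{top2} gives the same bound for $F$. After $N$ steps we obtain, for any velocity average $\rho$,
\begin{equation}\label{high}
\|\rho\|_{N,\Lambda+1}\lesssim\epsilon,\qquad\|F\|_{H^N(\Sigma_{\tau_*})}\lesssim\epsilon\,e^{(\Lambda+1)\tau_*}.
\end{equation}

\paragraph{Improvement of the bootstrap assumption.} Consider a slab of unit length in $[\tau_0,\tau_*]$ which contains the time $\tau$. By Sobolev's inequality and interpolation on this slab, and by \eqref{a}, \eqref{high} and \eqref{N},
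\begin{equation}\label{final}
\|\rho\|_{C^d(\Sigma_\tau)}\lesssim\|\rho\|_{H^{d+3}}\lesssim\|\rho\|_{L^2}^{1-\vartheta}\|\rho\|_{H^N}^{\vartheta}\lesssim\epsilon\,e^{-\nu\tau}.
\end{equation}
For $\tau\leq\tau_0$, the same bound follows from the local theory. The constant does not depend on $\tau_*$, so this strictly improves \eqref{boot} for small $\epsilon$. By continuity, \eqref{boot}, \eqref{high} and \eqref{final} hold up to $\tau_{\max}$.

\paragraph{Conclusion.} By Proposition \ref{vlasov}, the support of $f$ stays in a fixed compact subset of $\Pm$. By \eqref{high}, $F$ is bounded in $C^1$ on bounded time intervals. Hence $\tau_{\max}=+\infty$. Since $d\geq m$, \eqref{final} is the stated decay of the velocity averages.

Finally, Proposition \ref{decay} now applies for every $\tau_*$ with $\D\lesssim\epsilon$. The charge $q(\tau)$ converges to some $q_\infty=O(\epsilon)$, with $|F_{q(\tau)}-F_{q_\infty}|_m\lesssim\epsilon e^{-\nu\tau}$. The last two statements of Theorem \ref{main} then follow from \eqref{dec}. \qed

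\end{document}
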